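\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathscr{F}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\vir}{\operatorname{vir}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Cor}{\operatorname{Cor}}

\title[Invariance of GW cycles under a semismall flop]
{Invariance of Gromov--Witten cycles\\ under a semismall flop}
\author{Claude}
\date{Autonomous unpublished manuscript}

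\begin{document}

\begin{abstract}
We prove that under a semismall flop the virtual cycles of stable maps,
taken relative to the flopping contraction, are identified in all genera by
one constant correspondence after analytic continuation. This covers every
flop in dimension at most four, and the bound is sharp. For ordinary flops,
Mukai flops and threefold flops the identity holds in Chow groups.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Statement of the main results}

Let $f:X\dashrightarrow X'$ be a \emph{flop} of smooth complex projective
varieties of dimension $N$. Thus $f=\varphi'^{-1}\varphi$ for birational
morphisms $\varphi:X\to\bar X$ and $\varphi':X'\to\bar X$ onto a normal
projective variety, which contract no divisor and lower the Picard number by
one. The class $K_X$ has degree zero on contracted curves, and the transform
$L'$ of a $\varphi$-ample line bundle $L$ is $\varphi'$-antiample. Write
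$N_1$ for the lattice dual to the numerical classes of line bundles, so that
$N_1(X)=N_1(X')$. Let $\ell$ generate the kernel of $N_1(X)\to N_1(\bar X)$,
with $(L.\ell)>0$, and put $q=q^\ell$.

Iwao, Lee, Lin and Wang \cite{ILLW} proved that for a simple flop the graph
closure $[\bar\Gamma_f]$ identifies the ancestor potentials of $X$ and $X'$
after analytic continuation in $q$. We extend their theorem from numbers to
cycles, and from simple flops to a class of flops defined only by a
dimension condition.

Call $f$ \emph{semismall} if $X\times_{\bar X}X$ and $X'\times_{\bar X}X'$
have dimension $N$. Call it \emph{small}, in the sense of Goresky and
MacPherson, if moreover the diagonals are their only components of dimension
$N$. Every flop with $N\le4$ is semismall, since the exceptional loci have
dimension at most $N-2$. Threefold flops are small. In an \emph{ordinary}
$\bP^r$ flop or a \emph{Mukai} flop \cite{LLW} the exceptional loci $Z,Z'$
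are projectivized vector bundles over a smooth $S\subset\bar X$, with normal
bundles $\cO(-1)^{r+1}$, respectively $T^*\bP^r$, along the fibres. Ordinary
flops are small and Mukai flops are semismall. A simple flop is an ordinary
flop over a point.

For $b\in N_1(\bar X)$, call $(g,n,b)$ \emph{stable} if $b\neq0$ or
$2g+n\ge3$. For a smooth projective $Y$ over $\bar X$ put
\[
 \sM_{g,n,b}(Y)=\Mbar_{g,n}(\bar X,b)\times_{\bar X^n}Y^n .
\]
Stabilization and evaluation give maps
$\rho:\Mbar_{g,n+k}(Y,\beta)\to\sM_{g,n,b}(Y)$ for $\beta\mapsto b$ and
$k\geq0$. The \emph{ancestor cycles} of $Y$ are
\[
 \Omega^Y_{g,n,b}=\sum_{\beta\mapsto b}q^\beta\,
 \rho_*[\Mbar_{g,n}(Y,\beta)]^{\vir}.
\]
After removing a common monomial $q^{\beta_0}$ with $\beta_0\mapsto b$, we
regard $\Omega^X_{g,n,b}$ as a Laurent series in $q$ and
$\Omega^{X'}_{g,n,b}$ as one in $q^{-1}$.

\begin{theorem}\label{t:main}
Let $f$ be a semismall flop, and take the ancestor cycles in homology. There
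is a finite set $\Sigma\subset\C^*$ with the following properties.
\begin{enumerate}
\item[(i)] All $\Omega^X_{g,n,b}$ converge for small $q\neq0$, all
$\Omega^{X'}_{g,n,b}$ converge for large $q$, and they continue analytically
along every path in $\C^*\setminus\Sigma$.
\item[(ii)] For each such path from small to large $q$ there is an
$N$-dimensional cycle $\T=[\bar\Gamma_f]+\sum c_i[T_i]$ on
$X\times_{\bar X}X'$, with $c_i\in\C$, $T_i\ne\bar\Gamma_f$ and
$\T^{-1}=\T^t$, such that after continuation along the path
\[
 \T^{\otimes n}\,\Omega^X_{g,n,b}=\Omega^{X'}_{g,n,b}
 \qquad\text{for all stable }(g,n,b).
\]
\item[(iii)] If $f$ is small, these series are rational functions of $q$,
and $\T=[\bar\Gamma_f]$.
\end{enumerate}
In particular $\T$ identifies the total ancestor potentials $\mathscr A_X$
and $\mathscr A_{X'}$.
\end{theorem}

The last assertion follows by pairing with classes from $X^n$ and from the
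moduli of stable curves. One may equally pair with any class on
$\Mbar_{g,n}(\bar X,b)$. For the classical flops the identity is finer
still.

\begin{theorem}\label{t:chow}
For ordinary flops, Mukai flops and flops of threefolds,
Theorem~\ref{t:main} holds in Chow groups with complex coefficients. The
coefficients of each series span a finite dimensional subspace, in which
convergence is understood. For an ordinary $\bP^r$ flop such that some
divisor has degree one on the contracted lines, one can take
$\Sigma=\{(-1)^{r+1}\}$.
\end{theorem}

The last hypothesis is also in force in \cite[\S3.3]{ILLW}. Neither the
dimension condition on the fibre products nor the bound $N\le4$ can be
relaxed by one.

\begin{proposition}\label{p:sharp}
For every $N\ge5$ there is a flop whose two fibre products have dimension
$N+1$, such that no linear map $H^*(X)\to H^*(X')$ identifies the genus zero
three-point functions after analytic continuation in $q$.
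\end{proposition}

We do not prove the Chow version for all semismall flops. Our argument
reduces it to the nilpotence condition (N) of \S\ref{s:conj}.

\subsection{Outline of the contents}

Section~1 sets up descendents, ancestors and graph sums for cycles over
$\bar X$. Section~2 writes virtual localization as a graph sum and shows how
to isolate one fixed component.

Section~3 contains the main argument. We realize $X$ and $X'$ as the two
ends of a variety $M$ with a $\C^*$-action. The ancestor cycles of $M$ are
polynomial in the equivariant parameter. It follows that the contributions
of the two ends are defined over a quadratic extension of the coefficient
field and are Galois conjugate. Semismallness implies that their parts of
top dimension are $\Omega^X$ and $\Omega^{X'}$, up to correspondences of
degree zero. No degeneration, mirror theorem or semisimplicity is used.

In Section~4 we turn Galois conjugation into analytic continuation and prove
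Theorems~\ref{t:main} and \ref{t:chow}. Section~5 proves
Proposition~\ref{p:sharp} from an explicit formula, which is calculated in
the appendix.

\subsection{Some remarks on earlier work}

Invariance under flops was conjectured by Ruan \cite{Ru} and Wang
\cite{Wa}. Numerical invariance in all genera is due to Li and Ruan
\cite{LR} for threefolds, to \cite{LLW} for Mukai flops and to \cite{ILLW}
for simple flops. Ordinary flops were treated in genus zero in
\cite{LLW2,LLQW}. Recent work on simple flops and their singular toric
analogues includes \cite{CT,DS,CCL}, and toric wall-crossings are studied in
\cite{CIJ,CI}.

The general crepant transformation conjecture \cite{CR} allows the two
theories to differ by a Givental transformation. Our subject is the stronger
form in which no such transformation occurs. Semismallness plays the part
that the hard Lefschetz condition plays for orbifolds in \cite{CR}.

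Several ingredients are borrowed. Master spaces are due to Thaddeus
\cite{Th}. They were applied to higher genus invariants in \cite{Fan,CGL}
and to birational maps in genus zero in \cite{Ir,GYY}.
Proposition~\ref{p:loc} is a version for cycles of the localization formula
of \cite{Gi,CGT}. The idea of passing between fixed components by the
monodromy of spectral blocks appears in \cite{OAI}, where it transports
Virasoro constraints to projective bundles.

\section{Descendent and ancestor cycles}

\subsection{Correspondences}

We write $A_*$ either for Chow groups with complex coefficients or for their
images in Borel--Moore homology. All operations below commute with the cycle
map.

For $Y_1,Y_2$ smooth and projective over $\bar X$, put
$\Cor(Y_1,Y_2)=A_*(Y_1\times_{\bar X}Y_2)$. These correspondences compose,
and act on any fibre product over $\bar X$ with a factor $Y_1$, by refined
pull-back along a diagonal and push-forward \cite{CH}. A correspondence of
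dimension $\dim Y_1-k$ lowers dimension by $k$, and we say that it has
\emph{degree} $k$. For a semismall flop,
\begin{equation}\label{e:ss}
 \text{correspondences among $X$ and $X'$ have degree $\ge0$.}
\end{equation}
Indeed, if the fibres over a stratum of dimension $s$ have dimensions $d$
and $d'$, then $s+2d\le N$ and $s+2d'\le N$, so $s+d+d'\le N$. For a small
flop the same count shows that those of degree zero are multiples of the
diagonals or of the graph.

We write a cycle on $\sM_{g,n,b}(Y)$ as a form $\Omega(a_1,\dots,a_n)$, in
which $a_i$ is only a name for the $i$-th factor $Y$. Replacing $a_i$ by
$Ca_i$ means applying the transpose $C^t$ to that factor. Substituting a
class for $a_i$ means capping with it and pushing the factor forward. The
pairing $(a_1,a_2)$ is the diagonal, and $C^*$ is the adjoint of $C$.
Inserting $\sum T_\nu\otimes T^\nu$ in two slots means refined pull-back
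along the diagonal followed by push-forward. All formulas below are
therefore identities of cycles.

Let $\bar\psi_i$ be the cotangent classes of $\Mbar_{g,n}(\bar X,b)$. They
are nilpotent. For a power series $C(z)$ of correspondences put
\[
 \Omega\circ C=\Omega\big(C(\bar\psi_1)a_1,\dots,C(\bar\psi_n)a_n\big).
\]

\subsection{Descendents}

Denote the Novikov variables of $Y$ by $Q^\beta$, and fix a series
$\e(z)=O(Q)$ with values in $A^*(Y)[\![z]\!]$. Let
$\langle a_1\psi^{k_1},\dots,a_n\psi^{k_n}\rangle_{g,b}$ be the cycle
\[
 \sum_{k\ge0}\sum_{\beta\mapsto b}\frac{Q^\beta}{k!}\,\rho_*\Big(
 \prod_{i\le n}\psi_i^{k_i}\prod_{i>n}\ev_i^*\e(\psi_i)\cap
 [\Mbar_{g,n+k}(Y,\beta)]^{\vir}\Big).
\]
A bracket without subscripts has $g=0$ and $b=0$. For $n=1,2$ it is a cycle
on $Y$ or $Y\times_{\bar X}Y$. We need two variants. One is equivariant,
with $\e=0$. In the other the virtual class is twisted by the inverse
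equivariant Euler class of the derived push-forward of a bundle on $Y$, and
the pairing is divided by the Euler class of that bundle. There the $\psi_i$
are nilpotent, so power series may be inserted.

Define $\sS(z)=1+\sum_{k\ge1}\sS_kz^{-k}$ by
$(\sS_{k+1}a,a')=\langle a\psi^k,a'\rangle$. Let $[\ ]_+$ denote the part of
a series with nonnegative powers.

\begin{lemma}\label{l:S}
\begin{enumerate}
\item[(i)] For stable $(g,n,b)$, an insertion $a(\psi)$ may be replaced by
$[\sS a]_+(\bar\psi)$.
\item[(ii)] $(z+w)\langle\frac a{z-\psi},\frac{a'}{w-\psi}\rangle
=(\sS(z)a,\sS(w)a')-(a,a')$.
\item[(iii)] Let $\e=0$ and let $\omega$ be a divisor class. Put
$\partial Q^\beta=(\omega.\beta)Q^\beta$ and
$(Da,a')=\langle\omega,a,a'\rangle$. Then $z\partial\sS=D\sS-\sS\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the argument of \cite{KM}, on the stack of prestable curves with
components labelled by classes on $\bar X$. There $\psi_i-\bar\psi_i$ is the
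divisor on which the $i$-th point lies on a rational tail of class zero
carrying no other of the first $n$ points. By the splitting axiom \cite{Be},
the insertion $a\psi^{k+1}\bar\psi^l$ equals
$a\psi^k\bar\psi^{l+1}+(\sS_{k+1}a)\bar\psi^l$. Now iterate.

For (ii) put $u=1-[\e/z]_+$. The string equation gives
$\langle u(\psi),a,a'\rangle=(a,a')$ and
\[
 \Big\langle u(\psi),\frac a{z-\psi},\frac{a'}{w-\psi}\Big\rangle
 =\frac{z+w}{zw}\Big\langle\frac a{z-\psi},\frac{a'}{w-\psi}\Big\rangle
 +\frac{(a,a')}{zw}.
\]
As $\bar\psi=0$ on $\Mbar_{0,3}(\bar X,0)$, part (i) replaces $a/(z-\psi)$
by $\sS(z)a/z$ in any three-point bracket. This proves (ii). The same
replacement in the divisor equation for $\langle\omega,a/(z-\psi),a'\rangle$
proves (iii).
\end{proof}

\subsection{Graph sums}

Let $\Theta=(\Theta_{g,n,b})$ be any collection of symmetric cycles on the
spaces $\sM_{g,n,b}(Y)$, and let $V(z,w)=V(w,z)^*$ be a power series in
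$\Cor(Y,Y)$. Define $(e^V\Theta)_{g,n,b}$ as a sum over the connected graphs
$\Gamma$ of total type $(g,n,b)$ whose vertices have stable types. For each
$\Gamma$, place $\Theta$ at the vertices, insert
$\sum V(\bar\psi,\bar\psi')T_\nu\otimes T^\nu$ along the edges, push forward
by the gluing map, and divide by $|\operatorname{Aut}\Gamma|$. The sum is
finite. We have
\begin{equation}\label{e:rules}
 e^We^V\Theta=e^{V+W}\Theta,\qquad
 e^W(\Theta\circ R)=\big(e^{R(z)W(z,w)R(w)^*}\Theta\big)\circ R .
\end{equation}
Both rules use that gluing maps pull $\bar\psi$ back to $\bar\psi$. In the
first, each side is a sum over graphs with edges coloured by $V$ or $W$.

\section{Localization as a graph sum}

Let $T=\C^*$ act on a smooth projective variety $M$, with an invariant
morphism to $\bar X$. Let $\lambda$ be the equivariant parameter and $F=M^T$.
Our coefficients are $\C[\lambda^{\pm1}][\![Q]\!]$, with $\beta$ running
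over the lattice points of the closed cone of curves of $M$. Once $\lambda$
is inverted, restriction from $M$ to $F$ is an invertible correspondence.
Its inverse is division by $e_T(N_{F/M})$ followed by push-forward. We use
it to replace each factor $M$ by $F$. The pairing of $M$ becomes that of the
theory of $F$ twisted by $N_{F/M}$.

By virtual localization \cite{GP}, each coefficient of $Q$ in $\sS^M(z)$ is
a rational function of $z$. From now on we expand it at $z=0$.

\begin{proposition}\label{p:loc}
There are a series $\e(z)=O(Q)$ on $F$ and a power series $R(z)=1+O(Q)$ in
$\Cor(F,F)$ with the following property. Let
$\Theta_{g,n,b}=\langle a_1,\dots,a_n\rangle^F_{g,b}$ and $\sS=\sS^F$ be
formed in the twisted theory of $F$ with this $\e$. Then
\[
 \Omega^M=(e^V\Theta)\circ R,\qquad
 V(z,w)=\frac{1-R(z)R(w)^*}{z+w},\qquad \sS^M=R^{-1}\sS .
\]
\end{proposition}

\begin{proof}
A component of a $T$-fixed stable map is either \emph{fixed}, that is mapped
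into $F$, or \emph{moving}. A moving component is a rational cover of an
orbit closure with at most two special points, so $\rho$ contracts it. Call
a connected component of the union of the fixed components a \emph{vertex},
and call it \emph{essential} if $\rho$ does not contract it to a point.
Removing the essential vertices leaves rational trees lying over points of
$\bar X$. Each is a \emph{tail} (one attaching node and no marking), a
\emph{leg} (one node and one marking) or a \emph{bridge} (two nodes and no
marking).

The smoothing parameter of a node between a fixed and a moving component has
nonzero weight. Such nodes therefore persist in fixed families, and so does
this decomposition. Up to automorphisms, the fixed locus of a given type is
the fibre product over copies of $F$ of the fixed loci of the pieces. By the
normalization sequence, the virtual tangent complex is the sum of those of
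the pieces and the smoothing lines, minus one copy of $T_M$ for each node.
Its fixed part gives refined pull-back along the diagonal of $F$. Its moving
part gives the factor $e_T(N_{F/M})/(-\psi-\psi')$ at each node. We never
decompose the trees further, so the orbits need not be isolated.

Let the superscript ``mov'' denote the contribution of those fixed loci on
which the markings that carry $\psi$ lie on moving components. Define
\begin{gather*}
 (a,\e(z))=\Big\langle\frac a{-z-\psi}\Big\rangle^{\rm mov},\qquad
 (a,\mathsf L(z)a')=(a,a')+\Big\langle\frac a{-z-\psi},a'\Big\rangle^{\rm mov},\\
 (a,\mathsf B(z,w)a')=
 \Big\langle\frac a{-z-\psi},\frac{a'}{-w-\psi}\Big\rangle^{\rm mov}.
\end{gather*}
These are power series in $z$ and $w$, because the classes $\psi$ have
nonzero weights. Localization now expresses $\Omega^M$ as a sum over graphs
with stable vertices. Each vertex carries a twisted bracket of $F$, with
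$\e$ accounting for the tails. The legs carry $\mathsf L(\psi)$ and the
edges carry $\mathsf B(\psi,\psi')$. Lemma~\ref{l:S}(i) gives
$\Omega^M=(e^V\Theta)\circ R$ with
\[
 R=[\sS\mathsf L]_+,\qquad V=[\sS(z)\mathsf B(z,w)\sS(w)^*]_+ .
\]

Take the residue in $w$ of Lemma~\ref{l:S}(ii), divided by $z+w$, against a
power series $c(w)$. This gives
\begin{equation}\label{e:end}
 (a,c(-z))+\Big\langle\frac a{z-\psi},c(\psi)\Big\rangle^F
 =\big(\sS(z)a,[\sS c]_+(-z)\big).
\end{equation}
Now localize the two-point brackets of $M$. A marking that carries
$1/(z-\psi)$ lies either on a moving component or on a vertex. These are the
two terms on the left of \eqref{e:end}. Hence
\begin{align*}
 (\sS^M(z)a,a')&=(\sS(z)a,R(-z)a'),\\
 \Big\langle\frac a{z-\psi},\frac{a'}{w-\psi}\Big\rangle^M
 &=\Big\langle\frac a{z-\psi},\frac{a'}{w-\psi}\Big\rangle^F
 +\big(\sS(z)a,V(-z,-w)\sS(w)a'\big),
\end{align*}
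where the bracket of $F$ accounts for both markings lying on one vertex.
Multiply the second line by $z+w$ and use Lemma~\ref{l:S}(ii) for $M$ and
for $F$. We get $(z+w)V(z,w)=1-R(z)R(w)^*$. In particular
$R(-z)^*=R(z)^{-1}$, and the first line reads $\sS^M=R^{-1}\sS$.
\end{proof}

Let $\pi$ be the projector of $F$ onto one component $F_0$. Put
\begin{equation}\label{e:PW}
 P=R^{-1}\pi R,\quad \bar P=1-P,\quad
 W(z,w)=\frac{P(z)\bar P(w)^*+\bar P(z)P(w)^*}{z+w}.
\end{equation}
Since $P(-z)^*=P(z)$, the last expression is a power series. It depends on
$R$ only through $P$.

\begin{corollary}\label{c:block}
For an equivariant divisor $\omega$ on $M$, let $D$ and $\partial$ be as in
Lemma~\ref{l:S}(iii). Then
\[
 D_F:=R(0)DR(0)^{-1}=\omega+\partial\sS_1,\qquad z\partial P=[D,P].
\]
For $n\ge1$ we have
$(e^W\Omega^M)\circ P=(e^{\pi V\pi}\Theta^{F_0})\circ\pi R$.
\end{corollary}

\begin{proof}
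From $\sS=R\,\sS^M$ we get
$(z\partial\sS+\sS\omega)\sS^{-1}=(z\partial R+RD)R^{-1}$. The left side is
a series in $z^{-1}$ and the right side is a series in $z$. Their constant
terms give the first formula. Both $\sS$ and $\omega$ commute with $\pi$, so
$P=\sS^M\pi(\sS^M)^{-1}$, and the second formula follows from
Lemma~\ref{l:S}(iii).

With $\bar\pi=1-\pi$ we have $R(z)WR(w)^*=-\pi V\bar\pi-\bar\pi V\pi$. By
\eqref{e:rules},
\[
 (e^W\Omega^M)\circ P=(e^{\pi V\pi+\bar\pi V\bar\pi}\Theta)\circ\pi R .
\]
On the right no edge joins $F_0$ to another component, and the legs lie on
$F_0$. As the graphs are connected, all vertices lie on $F_0$.
\end{proof}

\section{The master space and its two ends}

\subsection{Construction}

Let $U\subset\bar X$ be the open set over which $\varphi$ and $\varphi'$ are
isomorphisms. Its complements in $X$ and $X'$ have codimension at least two.
A \emph{master space} is a smooth projective $T$-variety $M$ over $\bar X$
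such that $M|_U=\bP_U(L\oplus\cO)$ for some $\varphi$-ample $L$, with $T$
scaling $L$, and such that the closures of the zero and infinity sections
are $X$ and $X'$. These are fixed divisors, with equivariant normal classes
$\lambda+L$ and $-\lambda-L'$.

\begin{lemma}\label{l:master}
Every flop has a master space.
\end{lemma}

\begin{proof}
Put $\mathscr L_j=\varphi_*L^j=\varphi'_*L'^j$. After replacing $L$ by a
power, the algebras $\bigoplus_{j\ge0}\mathscr L_{\pm j}$ are generated in
degree one. Let
\[
 M_0=\operatorname{Proj}_{\bar X}\bigoplus_{k\ge0}\bigoplus_{|j|\le k}\mathscr L_j,
\]
with $T$ acting through the grading by $j$. The local sections of bidegree
$(k,j)=(1,1)$ define affine charts whose union is the total space of $L$
over $X$. Those of bidegree $(1,-1)$ give the total space of $L'^{-1}$ over
$X'$. These two smooth open sets cover $M_0|_U$. Take a projective
equivariant resolution $M\to M_0$ that is an isomorphism over the smooth
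locus.
\end{proof}

Fix $M$, with inclusions $i:X\to M$ and $i':X'\to M$, and let $\gamma$ be
the class of a fibre over $U$. Restricting divisors to $M|_U$ shows that
$\operatorname{Pic}M\to\operatorname{Pic}X$ is onto and that
\begin{equation}\label{e:classes}
 i'_*\beta=i_*\beta-(L.\beta)\gamma\qquad(\beta\in N_1(X)).
\end{equation}
We take $\omega=[X]+[X']$. Its weight is $\lambda$ on $X$, $-\lambda$ on
$X'$ and zero on the other fixed components. We write $\pi,P,W$ for the
operators \eqref{e:PW} of $X$, and $\pi',P',W'$ for those of $X'$.

\subsection{A quadratic extension}

Let $K_0\subset\bL$ be the fraction fields of $\C[\lambda][\![Q]\!]$ and
$\C[\lambda^{\pm1}][\![Q]\!]$. Define $x,y,\mu$ in the latter ring by
\[
 x-y=\lambda,\qquad xy=Q^\gamma,\qquad y=O(Q),\qquad\mu=x+y .
\]
Then $\mu^2=\lambda^2+4Q^\gamma$ and
$\C[\lambda^{\pm1}][\![Q]\!]=\C[x^{\pm1}][\![Q]\!]$.

We claim that $\mu\notin K_0$. Otherwise $\mu=u/v$ with
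$u,v\in\C[\lambda][\![Q]\!]$ not both divisible by $\lambda$. Setting
$\lambda=0$ gives $u^2=4Q^\gamma v^2\neq0$. Comparing lowest monomials shows
that $\gamma$ is divisible by two, contrary to $([X].\gamma)=1$.

Thus $K=K_0(\mu)\subset\bL$ has an involution $\sigma$ over $K_0$, with
$\sigma\mu=-\mu$ and $\sigma x=-y$. It commutes with $\partial$. For
$\beta\in N_1(X)$ we substitute
\begin{equation}\label{e:q}
 q^\beta=Q^{i_*\beta}x^{-(L.\beta)},\qquad\text{so that}\qquad
 \sigma(q^\beta)=Q^{i'_*\beta}(-x)^{(L.\beta)}
\end{equation}
by \eqref{e:classes}. Hence $\Omega^X(q)$ and $\Omega^{X'}(\sigma q)$ are
both well defined series in $Q$.

Let $\cV$ be a complex vector space and $\R\subset K$ a ring containing
$\C[\lambda][\![Q]\!]$. A $\cV$-valued series is \emph{defined over $\R$} if
it is a finite $\R$-linear combination of elements of
$\cV[\lambda][\![Q]\!]$. Applying linear functionals shows that $\sigma$ is
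well defined on such series. It commutes with all multilinear operations.
Equivariant virtual classes are polynomial in $\lambda$, and replacing a
factor $M$ by $F$ costs a bounded power of $\lambda$. So $\Omega^M_{g,n,b}$
and $D$ are defined over $\C[\lambda][\![Q]\!][1/\lambda]$, and $\sigma$
fixes them.

\subsection{Leading terms at the ends}

From now on the dimension of a cycle is counted with $\lambda$ treated as a
scalar. Both $\Omega^X_{g,n,b}$ and $\Omega^{X'}_{g,n,b}$ have pure
dimension $d_{g,n,b}=(N-3)(1-g)+n-(K_X.\beta_0)$.

\begin{lemma}\label{l:lead}
There are scalars $c,c'=1+O(Q)$ such that, modulo cycles of dimension less
than $d_{g,n,b}$,
\[
 \Theta^X_{g,n,b}=\lambda^{g-1}c^{2g-2+n}\,\Omega^X_{g,n,b}(q),\quad
 \Theta^{X'}_{g,n,b}=(-\lambda)^{g-1}c'^{\,2g-2+n}\,\Omega^{X'}_{g,n,b}(\sigma q).
\]
Moreover $D_F-\mu$ is nilpotent on $X$, and $D_F+\mu$ is nilpotent on $X'$.
\end{lemma}

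\begin{proof}
We treat $X$. The case of $X'$ follows on replacing $(\lambda,L,x)$ by
$(-\lambda,-L',-x)$ and using \eqref{e:q}.

For a scalar $t=O(Q)$ define $\tilde\e$ by
$\tilde\e(z)-z=[e^{t/z}(\e(z)-z)]_+$. Its derivative in $t$ is
$[\tilde\e/z]_+-1$. By the string equation, replacing $\e$ by $\tilde\e$
does not change $\Theta^X$, and it changes $\sS_1$ on $X$ by a scalar. Since
$\tilde\e(0)=\e(t)-t$, successive approximation gives a $t$ for which
$\tilde\e(0)$ has no component in $A^0(X)$. Then
\[
 \tilde\e(\psi)=(1-c^{-1})\psi+c^{-1}\tau+(\text{codimension}\ge2)
\]
for a scalar $c=1+O(Q)$ and a divisor class $\tau=O(Q)$. Each extra marking
raises the virtual dimension by one and carries a class of codimension at
least one. So only the two displayed terms contribute in top dimension. The
dilaton and divisor equations sum them to $c^{2g-2+n}e^{(\tau.\beta)}$. The
leading term of the twisting class is $\lambda^{g-1-(L.\beta)}$. For the
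first assertion it remains to show that $\tau=-L\log(x/\lambda)$.

The same count shows that the classes $\beta\neq0$ contribute to $\sS_1$ on
$X$ cycles of dimension at most $N-1$, which vanish over $U$. The class
$\beta=0$ contributes multiplication by
\[
 \sum_{k\ge1}\frac1{k!}\int_{\Mbar_{0,k+2}}\prod_{j=1}^k\tilde\e(\psi_j)
 =\sum_{k\ge1}(1-c^{-1})^{k-1}c^{-1}\tau+\dots=\tau+\cdots,
\]
where the dots have codimension at least two. Hence on $X$ the operator
$D_F$ is a scalar $\mu_0=\lambda+O(Q)$ plus terms of positive degree, which
are nilpotent. Over $U$ it is multiplication by
$\mu_0+L+\partial\tau+\cdots$.

On the $\bP^1$-bundle $p:M|_U\to U$ we have $D=\omega+2Q^\gamma p^*p_*$,
since multiple covers contribute zero for dimension reasons. Therefore
$D^2=(\lambda+L)^2+4Q^\gamma$ over $U$. This class comes from $U$, so it is
also $D_F^2$. Comparing terms of codimension zero and one gives $\mu_0=\mu$
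and
\[
 \partial\tau=(\lambda/\mu-1)L=-(2y/\mu)L=-L\,\partial\log x .
\]
Since $A^1(X)=A^1(U)$, the class $\tau$ is determined over $U$. It is thus a
series in $Q^\gamma$ without constant term, and $\tau=-L\log(x/\lambda)$.
\end{proof}

\subsection{Conjugacy of the two ends}\label{s:conj}

We now assume:
\begin{enumerate}
\item[(N)] \emph{The algebra $\Cor(F,F)$ has a nilpotent two-sided ideal of
finite codimension.}
\end{enumerate}
In homology this is automatic, because the algebra is finite dimensional.

By (N) and the Cayley--Hamilton theorem, $D$ is killed by a nonzero
polynomial over $\C[\lambda][\![Q]\!]$. Write it as
$(t^2-\mu^2)^k\chi(t)$ with $\chi(\mu)\neq0$. We may take $k\ge1$. Let
$\R_0\subset K$ be the ring generated by $\C[\lambda][\![Q]\!]$ and all
monomials $x^jQ^\beta$, with $j\in\mathbb Z$ and $\beta\in N_1(M)$. Put
\begin{equation}\label{e:Delta}
 \Delta=\lambda\mu\,\chi(\mu),\qquad\R=\R_0[1/\Delta].
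\end{equation}
This ring is stable under $\partial$.

\begin{lemma}\label{l:P}
The coefficients of $P(z)=\sum P_jz^j$ are defined over $\R$, and
$\sigma P=P'$.
\end{lemma}

\begin{proof}
The operator $D_F$ commutes with $\pi$. On the image of $\pi$, the operator
$D_F-\mu$ is nilpotent by Lemma~\ref{l:lead}. On the image of $1-\pi$ it is
invertible, because it reduces to $\omega-\lambda$ modulo $Q$. So $P_0$ is
the projector onto the generalized $\mu$-eigenspace of $D$. The polynomials
$(t-\mu)^k$ and $(t+\mu)^k\chi(t)$ are comaximal in $\R[t]$. Hence $P_0$,
and the inverse of $D-\mu$ on the image of $1-P_0$, are polynomials in $D$
over $\R$.

For $j\ge1$, the equations $P^2=P$ and $z\partial P=[D,P]$ give
\[
 P_j-P_0P_j-P_jP_0=\sum_{0<l<j}P_lP_{j-l},\qquad
 [D-\mu,P_j]=\partial P_{j-1}.
\]
The first determines the two diagonal blocks of $P_j$ with respect to $P_0$.
On each off-diagonal block, multiplication by $D-\mu$ is nilpotent from one
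side and invertible from the other. So the second determines these blocks by
a finite geometric series. By induction $P_j$ is defined over $\R$. Applying
$\sigma$ replaces $\mu$ by $-\mu$ in these formulas, and gives the formulas
that determine $P'$.
\end{proof}

\begin{proposition}\label{p:conj}
Let $f$ be semismall. There are invertible correspondences $C:X\to X$ and
$C':X\to X'$ of degree zero, with coefficients in $\bL$ and equal to the
identity over $U$, such that for all stable $(g,n,b)$ the cycle
$\Omega^X_{g,n,b}(q)\circ C$ is defined over $\R$ and
\[
 \sigma\big(\Omega^X_{g,n,b}(q)\circ C\big)=\Omega^{X'}_{g,n,b}(\sigma q)\circ C'.
\]
\end{proposition}

\begin{proof}
Let $n\ge1$ and put $\Xi=(e^W\Omega^M)\circ P\pi$, a cycle on
$\sM_{g,n,b}(X)$. It involves only finitely many coefficients of $P$, so it
is defined over $\R$. Corollary~\ref{c:block} and Lemma~\ref{l:P} give
\[
 \Xi=(e^{\pi V\pi}\Theta^X)\circ\pi R\pi,\qquad
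 \sigma\Xi=(e^{\pi'V\pi'}\Theta^{X'})\circ\pi'R\pi .
\]
By \eqref{e:ss}, no correspondence in these formulas raises dimension. For a
graph with $m$ edges we have $\sum_vd_{g_v,n_v,b_v}-mN=d_{g,n,b}-m$. So in
dimension $d_{g,n,b}$ there is no contribution from edges, from powers of
$\bar\psi$, or from correspondences of positive degree. By
Lemma~\ref{l:lead} the parts of this dimension are
\[
 \Xi^{\rm top}=\kappa^{g-1}\,\Omega^X(q)\circ C_1,\qquad
 \sigma\Xi^{\rm top}=\kappa'^{\,g-1}\,\Omega^{X'}(\sigma q)\circ C'_1 .
\]
Here $\kappa=\lambda c^2$ and $\kappa'=-\lambda c'^2$, while $C_1$ and
$C_1'$ are the degree zero parts of $c\,\pi R(0)\pi$ and $c'\pi'R(0)\pi$.
Note that $C_1=1+O(Q)$ is invertible.

Over $U$, the correspondences $C_1$ and $C'_1$ are scalars $s$ and $s'$. The
coefficient of $[\Mbar_{0,n}\times U]$ in $\Xi_{0,n,0}$ is $s^n/\kappa$. We
can also compute it from the definition of $\Xi$, at a point of
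$M_{0,n}\times U$. It is the integral of the $n$-th power of $P_0\pi1$ in
the equivariant quantum ring $\bL[\omega]/(\omega^2-\mu^2)$ of $\bP^1$.
There $\pi1=(\omega+\lambda)/2\lambda$, and $P_0$ is multiplication by the
idempotent $(\omega+\mu)/2\mu$, whose integral is $1/\mu$. So
$s^n/\kappa=(x/\lambda)^n/\mu$ for all $n\ge3$. Thus $s=x/\lambda$ and
$\kappa=\mu$ are units of $\R$. Applying $\sigma$ gives $s'=\sigma s$ and
$\kappa'=\sigma\kappa$. Put $C=C_1/s$ and $C'=C'_1/s'$. The asserted
identity follows for $n\ge1$.

Having degree zero and being the identity over $U$, the correspondences $C$
and $C'$ send $1$ to $1$. To get the case $n=0$, insert $1$ in the case
$n=1$, cap with an ample class from $\bar X$ if $b\neq0$ and with
$\bar\psi_1$ if $b=0$, and forget the marking.

It remains to invert $C'$. Inserting $1$ in one slot of the case $(0,3,0)$
gives $C'^tC'=\sigma(C^tC)$, which is invertible. So $C'$ has a left inverse
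$C''$. Let $\mathscr E$ and $\mathscr E'$ be the finite dimensional algebras
of self-correspondences of degree zero of $X$ and $X'$. Over $\bL$ we get
$\mathscr E\cong e\mathscr E'e$ with $e=C'C''$, so
$\dim\mathscr E\le\dim\mathscr E'$. By symmetry equality holds, and $e=1$.
\end{proof}

\section{Analytic continuation}

\subsection{Series in the extremal variable}

\begin{lemma}\label{l:rat}
We have $K\cap\C(\!(q)\!)=\C(q)$ inside $\bL$. For each nonzero
$\Delta\in\R_0$ there is a nonzero $\Delta_0\in\C[q^{\pm1}]$ such that every
Puiseux series in $q$ that is integral over $\R_0[1/\Delta]$ is integral
over $\C[q^{\pm1},1/\Delta_0]$.
\end{lemma}

\begin{proof}
Let $H$ be ample on $M$. Give $Q^\beta$ the weight $(H.\beta)$, and give $x$
the weight $(H.i_*\ell)/(L.\ell)>0$. Then $q$ has weight zero. By
\eqref{e:classes} the weight of $y$ is $-(H.i'_*\ell)/(L.\ell)$, which is
positive since a multiple of $-\ell$ is effective on $X'$. As
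$\lambda=x-y$, an element of $\R_0$ contains only finitely many monomials
$x^jQ^\beta$ below any given weight.

Group the monomials into cosets of $q^{\mathbb Z}$. The component of an
element of $\R_0$ in one coset is then a monomial times a Laurent
\emph{polynomial} in $q$. Multiplication by $\phi\in\C(\!(q)\!)$ acts on
each component separately. If $u\phi=v$ with $u,v\in\R_0$ and $u\neq0$, any
nonzero component of $u$ shows that $\phi$ is rational.

The class $i_*\ell$ is primitive, so the group of cosets is free abelian.
Give it a total order refining the weight, and let $\Delta_0$ be the Laurent
polynomial of the lowest component of $\Delta$. An integral equation has the
form $\Delta^k\phi^m+\sum_{j<m}u_j\phi^j=0$ with $u_j\in\R_0$. Its component
at the lowest coset of $\Delta^k$ is an equation over $\C[q^{\pm1}]$ with
leading coefficient $\Delta_0^k$.
\end{proof}

For a small flop we have $C=1$ and $C'=[\bar\Gamma_f]$, and this lemma
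already suffices. In general we must replace $C$ and $C'$ by a constant. Put
$\delta=q\,d/dq$.

\begin{lemma}\label{l:cont}
Let $G$ be a complex linear algebraic group and $B,B'\in G(\bL)$. Let
$(\cV_\alpha,v_\alpha,v'_\alpha)$ be a family of finite dimensional
representations with $v_\alpha\in\cV_\alpha(\!(q)\!)$ and
$v'_\alpha\in\cV_\alpha(\!(q^{-1})\!)$, closed under direct sums and under
$\delta$. Suppose that each $w_\alpha=Bv_\alpha(q)$ is defined over $\R$ and
that $\sigma w_\alpha=B'v'_\alpha(\sigma q)$.

Then all $v_\alpha$ and $v'_\alpha$ converge, and they continue along all
paths in $\C^*\setminus\Sigma$ for one finite set $\Sigma$. For each such
path from small to large $q$, one element of $G(\C)$ carries the
continuation of $v_\alpha$ to $v'_\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
\emph{Stabilizers.} Choose an algebraically closed field $\mathbb U$ and
embeddings $j,j':\bL\to\mathbb U$ with $j=j'\sigma$ on $K$. Embed
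$\C(\!(q)\!)$ by $j$, and embed $\C(\!(q^{-1})\!)$ by $j'$ after
$q\mapsto\sigma q$. These embeddings agree on $\C(q)$. The families $v,v',w$
now lie in one orbit of $G(\mathbb U)$.

Let $H\subset G$ be the subgroup fixing all coefficients of all $v_\alpha$.
By the Wronskian criterion, the derivatives of $v_\alpha$ span the same
space over $\C(\!(q)\!)$ as its coefficients. So the stabilizer of $v$ in
$G(\mathbb U)$ is $H(\mathbb U)$. Likewise the stabilizer of $v'$ comes from
a complex subgroup $H'$. The two groups are conjugate over $\mathbb U$,
hence over $\C$. After translating $v'$ by a constant we may assume $H=H'$.
Put $\bar G=N_G(H)/H$. By the noetherian property some $v_{\alpha_0}$ has
stabilizer exactly $H$.

\emph{Descent.} Suppose that $v_\alpha$ has stabilizer $H$. Its orbit is a
locally closed subvariety, defined over $\C(\!(q)\!)$ and also over $K$,
since it contains $w_\alpha$. A subvariety has a smallest field of
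definition, so by Lemma~\ref{l:rat} the orbit is defined over $\C(q)$. Its
$H$-fixed locus $O_\alpha$ is a $\bar G$-torsor over $\C(q)$ containing
$v_\alpha$ and $v'_\alpha$.

Choose a point $u_{\alpha_0}$ of $O_{\alpha_0}$ over a finite extension
$K_1$ of $\C(q)$. For every $\alpha$ the projection
$O_{\alpha\oplus\alpha_0}\to O_{\alpha_0}$ is an isomorphism, so this point
determines $u_\alpha\in\cV_\alpha^H\otimes K_1$. For any embeddings of $K_1$
into Puiseux series at $0$ and at $\infty$ we have
\[
 v_\alpha=hu_\alpha,\qquad v'_\alpha=h'u_\alpha\qquad\text{for all }\alpha,
\]
with points $h,h'$ of $\bar G$ over the two fields of Puiseux series.

\emph{The differential equation.} Let $\alpha_1$ be the index of the
derivative of $\alpha_0$. Differentiating $v_{\alpha_0}=hu_{\alpha_0}$ shows
that $\theta=h^{-1}\delta h$ satisfies
\[
 \theta\,u_{\alpha_0}=u_{\alpha_1}-\delta u_{\alpha_0}.
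\]
Since $\bar G$ acts freely on $O_{\alpha_0}$, this linear equation over
$K_1$ has a unique solution. Hence $\theta\in\operatorname{Lie}\bar G\otimes
K_1$, and also $h'^{-1}\delta h'=\theta$. In a faithful representation, $h$
and $h'$ are formal fundamental matrices of the algebraic system
$\delta h=h\theta$. A meromorphic system with a fundamental matrix of
Puiseux series is regular singular, and that matrix converges. So $h$ and
$h'$ converge, and they continue away from the branch points of $K_1$ and
the poles of $\theta$. Given a path, use at $\infty$ the embedding of $K_1$
obtained by continuation. Then $h'h^{-1}$ is a constant in $\bar G(\C)$, and
any lift to $N_G(H)$ carries $v$ to $v'$.

\emph{Poles.} The families $u$ and $w$ are algebraic over $K$ and lie in one
orbit, so $u=B_1w$ for some $B_1\in G(\bar K)$. Enlarge $\Delta$ so that the
coordinates of $B_1$ are integral over $\R$. By Lemma~\ref{l:rat}, the poles
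in $\C^*$ of all $u_\alpha$ then lie over the zeros of one $\Delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We prove the theorem for either meaning of $A_*$, assuming (N). The
invertible correspondences $X\to X'$ of degree zero that are the identity
over $U$ form a complex variety. It has the $\bL$-point $C'$, hence a
complex point $\Phi$. Let $G$ be the group of invertible elements of
$\mathscr E$ that are the identity over $U$. It acts diagonally on
$A_*(\sM_{g,n,b}(X))$.

Consider the pairs
\[
 v=q^{-\beta_0}\,\Omega^X_{g,n,b},\qquad
 v'=q^{-\beta_0}\,\Omega^{X'}_{g,n,b}\circ\Phi .
\]
By Proposition~\ref{p:conj} they satisfy the relation of Lemma~\ref{l:cont}
with $B=C^t$ and $B'=(\Phi^{-1}C')^t$. So do their derivatives. Indeed
$CL=L$ and $C'L=L'$, since this holds over $U$, and inserting $L$ at an
extra marking acts as $(L.\ell)\delta+(L.\beta_0)$.

Apply Lemma~\ref{l:cont} to the images of these pairs and their derivatives
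in all finite dimensional quotient modules over $\mathscr E^{\otimes n}$,
and to direct sums of them. Every linear functional factors through such a
quotient, so every linear functional of $v$ or $v'$ converges. The
coefficients of each series therefore span a finite dimensional space:
otherwise some functional would grow arbitrarily fast on them. We obtain
(i), and a constant invertible $\T$ with $\Omega^X=\Omega^{X'}\circ\T$ after
continuation. Inserting $1$ in the case $(0,3,0)$ gives $\T^t\T=1$. This
proves (ii).

If $f$ is small, then $G$ is trivial and $\T=[\bar\Gamma_f]$. The series $v$
is itself defined over $\R$. By Lemma~\ref{l:rat} it is rational, with poles
in $\C^*$ only at the zeros of the polynomial $\Delta_0$ attached to
\eqref{e:Delta}.
\end{proof}

\begin{remark}
Let $Z$ be the exceptional locus. The operator $\sS^X-1$ for $\e=0$ is
supported on $Z\times Z$. If $\alpha|_Z=0$, Lemma~\ref{l:S}(i) therefore
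replaces $\alpha\psi^k$ by $\alpha\bar\psi^k$. Such classes come from
$H^*_c(U)$, on which $\T$ is the identity. So Theorem~\ref{t:main} also
gives the invariance of mixed invariants whose descendents are attached to
such classes; compare \cite[Theorem~0.2]{ILLW}.
\end{remark}

\subsection{Chow groups}

In this subsection $A_*$ denotes Chow groups. We say that an algebra
satisfies (N) if it has a nilpotent ideal of finite codimension.

\begin{lemma}\label{l:N}
Let $1=\sum e_j$ be a finite decomposition into orthogonal idempotents in a
complex algebra $\mathscr A$. If every $e_j\mathscr Ae_j$ satisfies {\rm(N)},
so does $\mathscr A$.
\end{lemma}

\begin{proof}
By lifting idempotents we may assume that each $e_j\mathscr Ae_j$ is local,
with residue field $\C$ and nilpotent maximal ideal. The non-isomorphisms in
$e_i\mathscr Ae_j$ form a subspace of codimension at most one, and the sum
of these subspaces is an ideal. A long nonzero product of such elements
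passes many times through one $e_j$, so it contains a long product in the
maximal ideal of $e_j\mathscr Ae_j$. Hence the ideal is nilpotent.
\end{proof}

By \eqref{e:ss}, the algebras $\Cor(X,X)$ and $\Cor(X',X')$ satisfy (N),
with the ideal of elements of positive degree. So only the other fixed
components need attention. For an ordinary or Mukai flop, the blow-ups of
$X$ along $Z$ and of $X'$ along $Z'$ are the same variety $Y$, with the same
exceptional divisor $E$ \cite{LLW}.

\begin{lemma}\label{l:chain}
An ordinary or Mukai flop has a master space whose fixed components are
$X$, $X'$, $Z$, $Z'$ and copies of $E$.
\end{lemma}

\begin{proof}
Let $H$ and $H'$ be the pull-backs to $Y$ of $L$ and $-L'$. Then
$H+H'=-mE$, and we may assume $m\ge2$. Blow up $\bP_Y(H\oplus\cO)$ $m$
times, each time along the copy of $E$ in the current infinity section. Over
$E$ the result $\tilde M$ is a chain of $\bP^1$-bundles $D_0,\dots,D_m$. The
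bundle $D_j$ joins two fixed copies $E_j$ and $E_{j+1}$ of $E$, and the
normal class of $E_j$ in $D_j$ is
\[
 H+jE=\tfrac1m\big((m-j)H-jH'\big).
\]
So $D_0$ and $D_m$ are pulled back from $\bP^1$-bundles on $Z$ and $Z'$.
They are disjoint, and they are projective bundles over those
$\bP^1$-bundles, with normal bundle $\cO(-1)$ on the fibres. By the
criterion of Fujiki and Nakano \cite{FN} they can be blown down,
equivariantly, to a complex manifold $M$. Its fixed components are
$X,Z,E_2,\dots,E_{m-1},Z',X'$.

It remains to show that $M$ is projective. Choose a $\mathbb Q$-divisor
$\mathscr H$ on $\tilde M$ that has degree $m$ on the fibres of every
$D_j\to E$ and restricts to $\binom{m+1}2H$ on the zero section. Then
\[
 \mathscr H|_{E_j}=\tbinom{m+1-j}2H+\tbinom j2H'.
\]
Degenerating curves by $T$ shows that the cone of curves of $\tilde M$ over
$\bar X$ is generated by those fibres and by the lines in the fibres of
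$E_j\to Z$ and $E_j\to Z'$. So $\mathscr H$ is nef over $\bar X$. It
vanishes exactly on the face spanned by the two classes of lines contracted
above, on which $K_{\tilde M}$ is negative. An irreducible curve in this
face has negative degree on $D_0$ or $D_m$. It therefore lies in that
divisor, and then in a contracted fibre. Thus $M$ is the projective variety
given by the contraction theorem for this face.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:chow}]
\emph{Ordinary and Mukai flops.} The varieties $Z$, $Z'$ and $E$ are
iterated projective bundles over $S$. Their algebras of correspondences are
matrix algebras over $A^*(S)$, which satisfy (N). Apply
Lemmas~\ref{l:N} and \ref{l:chain}.

\emph{Threefolds.} Take any master space and a fixed component
$F_0\neq X,X'$. It lies over a point of $\bar X$. General orbits run from
$X$ to $X'$, so $F_0$ has normal weights of both signs, and
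$\dim F_0\le2$.

If $F_0$ is a surface, its attracting set is a divisor in $M$. A general
point of this divisor has an invariant affine neighbourhood with finite
stabilizers. The quotient is a normal threefold birational to $X$, with a
divisor birational to $F_0$. This divisor lies over a point of $\bar X$, so
it is exceptional over the smooth variety $X$. By Abhyankar's theorem
\cite[VI.1.2]{Ko} it is ruled.

In all cases the motive of $F_0$ is a sum of Tate twists of the motive of a
point and of motives $h^1$ of curves. The correspondences of $h^1$ have
nonnegative degree, and those of degree zero form the finite dimensional
endomorphism algebra of the Jacobian. So Lemma~\ref{l:N} gives (N).

\emph{The pole.} Let $f$ be ordinary, and let $L$ have degree one on the
contracted lines. Near a point of $S$, choose $r+1$ sections of
$\mathscr L_1$ and $r+1$ sections of $\mathscr L_{-1}$ that restrict to
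homogeneous coordinates on the fibres of $Z$ and $Z'$. By the theorem on
formal functions and the vanishing of $H^1(\bP^r,\cO(j))$ for $j\ge-1$, such
sections exist, and their monomials generate the ideal of $S$ and all
$\mathscr L_j$. Thus the variety $M_0$ of Lemma~\ref{l:master} has embedding
dimension $\dim S+2r+2=N+1$ along $S$, and it is smooth. Take $M=M_0$. Its
fixed locus is $X\sqcup S\sqcup X'$. Its fibres over $S$ consist of two
copies of $\bP^{r+1}$. Their lines have first Chern number one and Novikov
monomials $qx$ and $y/q$.

On $S$ the operator $D_F$ is a scalar $\nu=O(Q)$ plus a nilpotent term. The
trace of $D$ on the free $\C[\lambda]$-module $H^*_T(M)$ is
$\nu\dim H^*(S)$, because the eigenvalues $\pm\mu$ cancel. So $\nu$ is a
polynomial, homogeneous of degree one. That is, $\nu=c_1qx+c_2y/q$ with
$c_1,c_2\in\C$. We may take $\chi=(t-\nu)^k$, and then
\[
 \Delta=(x^2-y^2)\big(x(1-c_1q)+y(1-c_2/q)\big)^k .
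\]
Since $x$ and $y$ lie in different cosets of $q^{\mathbb Z}$, the polynomial
$\Delta_0$ has at most one zero in $\C^*$. The genus zero three-point
functions have a pole at $(-1)^{r+1}$ \cite{LLW,LLW2}, so that is the zero.
\end{proof}

\section{An explicit formula for a flop of fivefolds}

We use a compactification of the flop of Abuaf \cite{Se}. Let
$Z\subset\operatorname{Gr}(2,4)$ be the Lagrangian Grassmannian, a quadric
threefold, with tautological bundle $\mathscr S$. Put
$\mathscr N=\mathscr S\otimes\det\mathscr S$, so that $\det\mathscr N=K_Z$.
On $Z'=\bP^3$ let $\mathscr N'$ be the bundle with fibre
$p^{\otimes2}\otimes p^\perp/p$ at a line $p\subset\C^4$. Let
\[
 X=\bP_Z(\mathscr N\oplus\cO),\qquad X'=\bP_{Z'}(\mathscr N'\oplus\cO).
\]
Blowing up either zero section gives $\bP_E(\cO(-1,-1)\oplus\cO)$, where $E$
is the flag variety of $\mathrm{Sp}_4$. Contracting either zero section
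gives the projective cone $\bar X$ over $E$. This is a flop of fivefolds,
and both fibre products have dimension six.

Let $h$ and $\alpha$ be the pull-backs to $X$ of the hyperplane and point
classes of $Z$. Let
\[
 \mathsf A(t)=\sum_{d\ge0}a_dt^d=1+3t+19t^2+\cdots,\qquad
 a_d=\sum_k\binom dk^2\binom{d+k}k,
\]
be the series of Ap\'ery's numbers for $\zeta(2)$. In the appendix we prove
\begin{equation}\label{e:apery}
 \sum_{d\ge0}\langle h,h,\alpha\rangle^X_{0,3,d\ell}\,q^d
 =\frac{(2+q)\mathsf A(-q)-2}5=-q+7q^2-55q^3+\cdots .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
We use the modular parametrization of $\mathsf A$ \cite{Beu,Za}. There is a
Hauptmodul $t(\tau)$ for the torsion-free group $\Gamma_1(5)$, with
$t(i\infty)=0$, which makes the upper half plane the universal cover of
$\C^*\setminus\{t^2+11t=1\}$. Moreover $\phi(\tau)=\mathsf A(t(\tau))$ is a
modular form of weight one.

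A branch of $\mathsf A$ near $t=\infty$ is the restriction of $\phi$ to a
neighbourhood of a cusp other than $i\infty$. The local monodromy is a
parabolic element $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$
fixing that cusp, so $c\neq0$. It multiplies $\phi$ by the nonconstant
function $c\tau+d$. Hence no branch of \eqref{e:apery} is single valued near
$q=\infty$. But every three-point function of $X'$ with $b=0$ is a power
series in $q^{-1}$. This proves the case $N=5$. For $N>5$, take the product
with $\bP^{N-5}$ and multiply $\alpha$ by its point class.
\end{proof}

\section{Appendix: The calculation of \eqref{e:apery}}

Put $n_d=\langle\alpha\rangle^X_{0,1,d\ell}$. The left side of
\eqref{e:apery} is $\sum_{d\ge1}d^2n_dq^d$. The $n_d$ are invariants of the
total space of $\mathscr S\otimes\det\mathscr S$ over
$\operatorname{Gr}(2,4)$, twisted by the convex bundle $\cO(1)$. This total
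space is a quotient of a vector space by $\mathrm{GL}_2$, and a torus with
parameters $\lambda_0,\dots,\lambda_4$ acts on it with isolated fixed
points. Let $H_1,H_2$ be the Chern roots of $\mathscr S^*$, and put
$H=H_1+H_2$. By \cite{We}, the twisted $I$-function is
$1+\sum_{d\geq1}I_dq^d$ with
\begin{multline*}
 I_d=(-1)^d\prod_{k=1}^d(H+kz)\sum_{d_1+d_2=d}
 \frac{H_1-H_2+(d_1-d_2)z}{H_1-H_2}\\
 \times\prod_{i=1}^2\frac{\prod_{k=0}^{d+d_i-1}(\lambda_0-H-H_i-kz)}
 {\prod_{j=1}^4\prod_{k=1}^{d_i}(H_i-\lambda_j+kz)} .
\end{multline*}
The two factors with $k=0$ form the Euler class $e$ of
$\mathscr S\otimes\det\mathscr S$. The quotient $I_d/e$ is regular at
$H_i=\lambda_j=0$ and homogeneous of degree $-2$. So $I=1+O(z^{-2})$. For
such semi-positive targets the mirror theorem \cite{CK} then says that $I$
is the small $J$-function, whose coefficient of $q^dz^{-2}$ is $n_de$.

Thus $n_d$ is the value of $I_d/e$ at $z=1$ and $H_i=\lambda_j=0$. Approach
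this point along $H_1=\lambda_1=\epsilon$, $H_2=\lambda_2=-\epsilon$, with
the other $\lambda_j$ zero. Write $(x)_k=x(x+1)\cdots(x+k-1)$ and put
$a=2\epsilon-d$, $b=\epsilon-d$, $c=\epsilon+d$. Then $I_d/e$ becomes
\begin{multline*}
 \frac{a\,(1+\epsilon)_{d-1}(1-\epsilon)_{2d-1}}
 {2\epsilon\,(1-2\epsilon)_d(1-\epsilon)_d^2}\\
 \times\sum_{k=0}^d(-1)^k\frac{a+2k}a\,
 \frac{(a)_k(b)_k^2(c)_k(-d)_k}{k!\,(1+a-b)_k^2(1+a-c)_k(1+a+d)_k}.
\end{multline*}
By Whipple's transformation of a well-poised ${}_6F_5(-1)$
\cite[\S4.4]{Ba}, the sum equals
\[
 \frac{(1+a)_d}{(1+a-c)_d}\;
 {}_3F_2(1+a-2b,\,c,\,-d;\ 1+a-b,\,1+a-b;\ 1).
\]
As $\epsilon\to0$ the product of the two prefactors tends to $d^{-2}$. So
\[
 d^2n_d={}_3F_2(d+1,d,-d;1,1;1).
\]

Put $b_d={}_3F_2(d+1,d+1,-d;1,1;1)$. The classical transformation
\[
 {}_3F_2(-d,u,v;s,t;1)=\frac{(t-u)_d}{(t)_d}\,
 {}_3F_2(-d,u,s-v;s,u+1-d-t;1)
\]
gives $b_d=(-1)^da_d$. With $u_k=(d)_k^2(-d)_k/k!^3$ we have, for $d\geq1$,
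\begin{align*}
 2b_d+b_{d-1}-5d^2n_d&=\frac2{d^2}\sum_{k=0}^d(k^2-dk-d^2)u_k\\
 &=\frac2{d^3}\sum_{k=0}^d\big((k+1)^3u_{k+1}-k^3u_k\big)=0 .
\end{align*}
This is \eqref{e:apery}.

\begin{thebibliography}{99}

\bibitem{Ba} W.~N.~Bailey, \emph{Generalized hypergeometric series},
Cambridge Univ. Press, 1935.

\bibitem{Be} K.~Behrend, \emph{Gromov--Witten invariants in algebraic
geometry}, Invent. Math. 127 (1997).

\bibitem{Beu} F.~Beukers, \emph{Irrationality proofs using modular forms},
Ast\'erisque 147--148 (1987), 271--283.

\bibitem{CGL} H.-L.~Chang, S.~Guo and J.~Li, \emph{Polynomial structure of
Gromov--Witten potential of quintic $3$-folds}, Ann. of Math. 194 (2021).

\bibitem{CT} J.-C.~Chen and H.-H.~Tseng, \emph{Descendant and Fourier--Mukai
equivalences for simple flops}, arXiv:2604.09962.

\bibitem{CCL} T.-C.~Chen, J.-H.~Chong and H.-W.~Lin, \emph{Quantum
invariance under non-smooth toric flops of the simplest type},
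arXiv:2608.24066.

\bibitem{CK} I.~Ciocan-Fontanine and B.~Kim, \emph{Wall-crossing in genus
zero quasimap theory and mirror maps}, Algebr. Geom. 1 (2014);
arXiv:1304.7056.

\bibitem{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro
constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem{CI} T.~Coates and H.~Iritani, \emph{A Fock sheaf for Givental
quantization}, Kyoto J. Math. 58 (2018).

\bibitem{CIJ} T.~Coates, H.~Iritani and Y.~Jiang, \emph{The crepant
transformation conjecture for toric complete intersections}, Adv. Math. 329
(2018).

\bibitem{CR} T.~Coates and Y.~Ruan, \emph{Quantum cohomology and crepant
resolutions: a conjecture}, Ann. Inst. Fourier 63 (2013); arXiv:0710.5901.

\bibitem{CH} A.~Corti and M.~Hanamura, \emph{Motivic decomposition and
intersection Chow groups I}, Duke Math. J. 103 (2000).

\bibitem{DS} A.~D\"anzer and Y.~Schuler, \emph{Gromov--Witten theory of the
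local model of the standard flop}, arXiv:2611.01260.

\bibitem{Fan} H.~Fan, \emph{Chern classes and Gromov--Witten theory of
projective bundles}, Amer. J. Math. 143 (2021).

\bibitem{FN} A.~Fujiki and S.~Nakano, \emph{Supplement to ``On the inverse
of monoidal transformation''}, Publ. RIMS 7 (1971/72).

\bibitem{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization
of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual
classes}, Invent. Math. 135 (1999).

\bibitem{GYY} Z.~Gu, S.~Yu and T.~Y.~Yu, \emph{Quantum cohomology of
variations of GIT quotients and flips}, arXiv:2508.15770.

\bibitem{Ir} H.~Iritani, \emph{Quantum cohomology of blowups},
arXiv:2307.13555.

\bibitem{ILLW} Y.~Iwao, Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang,
\emph{Invariance of Gromov--Witten theory under a simple flop}, J. Reine
Angew. Math. 663 (2012); arXiv:0804.3816.

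\bibitem{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.

\bibitem{KM} M.~Kontsevich and Yu.~Manin, \emph{Relations between the
correlators of the topological sigma-model coupled to gravity}, Comm. Math.
Phys. 196 (1998).

\bibitem{LLQW} Y.-P.~Lee, H.-W.~Lin, F.~Qu and C.-L.~Wang, \emph{Invariance
of quantum rings under ordinary flops III}, arXiv:1401.7097.

\bibitem{LLW} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Flops, motives, and
invariance of quantum rings}, Ann. of Math. 172 (2010), 243--290.

\bibitem{LLW2} Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang, \emph{Invariance of
quantum rings under ordinary flops I, II}, Algebr. Geom. 3 (2016);
arXiv:1109.5540, arXiv:1311.5725.

\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and
Gromov--Witten invariants of Calabi--Yau $3$-folds}, Invent. Math. 145
(2001).

\bibitem{OAI} OpenAI, \emph{Virasoro constraints under projectivization},
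preprint, October 2026, github.com/openai/math.

\bibitem{Ru} Y.~Ruan, \emph{Surgery, quantum cohomology and birational
geometry}, Amer. Math. Soc. Transl. Ser.~2, 196 (1999).

\bibitem{Se} E.~Segal, \emph{A new $5$-fold flop and derived equivalence},
Bull. Lond. Math. Soc. 48 (2016).

\bibitem{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips},
J. Amer. Math. Soc. 9 (1996).

\bibitem{Wa} C.-L.~Wang, \emph{$K$-equivalence in birational geometry},
arXiv:math/0204160.

\bibitem{We} R.~Webb, \emph{The abelian-nonabelian correspondence for
$I$-functions}, Int. Math. Res. Not. (2023); arXiv:1804.07786.

\bibitem{Za} D.~Zagier, \emph{Integral solutions of Ap\'ery-like recurrence
equations}, CRM Proc. Lecture Notes 47 (2009).

\end{thebibliography}

\end{document}
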